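# Efficient estimation of volatility functionals when volatility is rough

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jacod and Rosenbaum showed that $\int_0^1 g(c_s)\,ds$ can be estimated efficiently, at rate $n^{-1/2}$, from $n$ price increments when the spot covariance $c$ is an Itô semimartingale. We prove that the same rate and asymptotic variance are attainable under rough volatility, for every Hurst index $H>0$. The volatility may be driven by a nonlinear stochastic Volterra system with unknown coefficients, unknown Hurst indices, leverage and jumps. We also prove that path regularity alone cannot give such a result. Over all adapted volatilities of Hölder regularity $\gamma<1/2$, the minimax rate is exactly $n^{-2\gamma/(2\gamma+1)}$.

## 1. Introduction

A $d$-dimensional log-price $X$ with spot covariance $c$ is observed at times $j/n$, $0\le j\le n$. We want to estimate
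$$V=\int_0^1 g(c_s)\,ds .$$
Quarticity, integrated betas and integrated correlations are of this form.

**Known results.** When $c$ is an Itô semimartingale, Jacod and Rosenbaum [10, 11] constructed $\sqrt n$-consistent estimators with conditional asymptotic variance
$$\Sigma=2\int_0^1\operatorname{tr}\big[(c_s\nabla g(c_s))^2\big]\,ds .$$
This is the efficiency bound in the models where a bound is known [4, 14, 16]. Jackknife and kernel versions are given in [15, 5]. Li and Liu [14] allow an additional long-memory component, such as a fractional Brownian motion with $H>1/2$.

Empirical work points instead to $H\approx0.1$ [7]. In that regime there is an inference theory for $H$ [3] and for leverage [2], with rate $n^{-1/(4H+2)}$. To my knowledge, no $\sqrt n$ theory for general $g$ has been available for rough volatility.

The obstruction is already visible for quarticity. Suppose we knew the exact average $\bar c_j$ of $c$ on each sampling interval $I_j$. Then
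$$\int_0^1c_s^2\,ds-\frac1n\sum_j\bar c_j^{\,2}=\frac n2\sum_j\iint_{I_j^2}(c_s-c_t)^2\,ds\,dt,$$
which has order $n^{-2H}$. For $H<1/4$, the movement of volatility between observations matters more than the statistical error.

**New results.** Theorem 1 gives a feasible central limit theorem with rate $\sqrt n$ and variance $\Sigma$ for arbitrarily rough Volterra volatility. Proposition 2 shows that $\Sigma$ is still an information bound. Theorem 3 finds the minimax rate when only regularity is assumed. At regularity $0.1$ that rate is $n^{-1/6}$, against $n^{-1/2}$ under Volterra dynamics.

The proof of Theorem 1 has three ingredients.

1. The bias has an expansion in powers of the sampling step, accurate beyond $n^{-1/2}$.
2. A nonlinear extrapolation across sampling frequencies removes this expansion without knowing its exponents.
3. An observable martingale correction recovers the efficiency lost by using lower frequencies.

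## 2. Model, estimator and results

### The model

On a filtered space satisfying the usual conditions, let $W$ be a multidimensional Brownian motion. We assume
$$X_t=X_0+\int_0^t\mu_s\,ds+\int_0^t\sigma(Y_s)\,dW_s+\mathcal J_t,\qquad c_t=c(Y_t),\quad c=\sigma\sigma^{\top},$$
where $Y$ is a càdlàg adapted process in $\mathbb R^q$ such that
$$Y^a_t=Z^a_t+\int_0^t(t-s)^{H_a-1/2}\,\eta^a(Y_s)\,dW_s,\qquad a=1,\dots,q. \tag{1}$$
The assumptions are as follows.

* Each $H_a$ lies in $(0,1/2)$. The drift $\mu$ is progressive and locally bounded.
* $Z$ is the sum of a semimartingale and a càdlàg adapted process of finite $p$-variation, for some $p<2$.
* $\sigma$ and $\eta$ are locally bounded Borel functions, and are $C^\infty$ on an open set $D\subset\mathbb R^q$.
* $g$ is $C^\infty$ on an open convex set $O\supset c(D)$ of symmetric matrices. We set $g=0$ and $\nabla g=0$ outside $O$.
* $\mathcal J_t=\int_0^t\!\int\zeta(s,z)\,\mathfrak p(ds,dz)$, where $\mathfrak p$ is a Poisson measure with intensity $ds\,\lambda_0(dz)$ and $\zeta$ is predictable. For some $r\in(0,1)$, up to each time of a localizing sequence, $|\zeta|^r\wedge1$ is bounded by a deterministic $\lambda_0$-integrable function. This is the jump assumption of [11].

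Let $\Omega_0$ be the event that the closure of $\{Y_t:t\le1\}$ lies in $D$. If $D=\mathbb R^q$, then $\Omega_0=\Omega$.

The same $W$ drives $X$ and $Y$, so leverage is unrestricted. The process $Z$ absorbs Volterra drifts, volatility jumps, fractional components with index above $1/2$, and the pre-zero part of a Mandelbrot–Van Ness integral. The model therefore contains the rough Bergomi, rough fractional Ornstein–Uhlenbeck and quadratic rough Heston models. It contains the rough Heston model on the event that the variance stays positive. With $\eta=0$, the matrix $\sigma$ can be any semimartingale.

We say that **(B)** holds if, in addition:

* $\sigma,\eta,g$ are everywhere smooth and compactly supported;
* the bounds on $\mu$ and $\zeta$ hold without localization;
* $Z=Z_0+N+A$, where $N$ is a bounded martingale and the $p$-variation of $A$ is bounded by a constant, with $1<p<2$.

Under (B) we only need $Y$ to be progressively measurable.

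### The estimator

Let $\Gamma$ be the set of nonempty finite sums of numbers $H_a+H_b$. The statistician needs only two bounds:
$$0<H\le\min_aH_a,\qquad J\ge\max\big(1,\ \#(\Gamma\cap(0,\tfrac12+H))\big).$$
If there is a single unknown Hurst index, $J=\lceil1/(4H)\rceil$ suffices. Choose $\kappa$, $\varpi$ and an integer $Q$ with
$$0<\kappa<\frac{2H}{1+2H},\qquad (Q+1)\kappa>\frac12,\qquad \max\Big(\frac1{4-2r},\frac{1-\kappa}2\Big)<\varpi<\frac12 .$$
Put $k_n=\lceil n^\kappa\rceil$ and $u_n=n^{-\varpi}$.

**Corrected plug-in statistics.** For integers $k\ge1$ and $l\ge0$, let $\delta=2^l/n$ and $h=k\delta$. For $t\in h\mathbb N_0$ define
$$\hat c_t=\frac1h\sum_{j=1}^k x_jx_j^\top1_{\{|x_j|\le u_n\}},\qquad x_j=X_{t+j\delta}-X_{t+(j-1)\delta}.$$
Define $\check c_t$ in the same way on the same block $[t,t+h]$, but using all increments of step $1/n$. With $\mathcal T=\{t\in h\mathbb N:h\le t\le1-h\}$, set
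$$S(k,l)=h\sum_{t\in\mathcal T}\Big[g(\hat c_t)+\nabla g(\hat c_{t-h})\cdot(\check c_t-\hat c_t)\Big].$$

**Jackknife.** Following the idea of [15], choose $\mathsf w_0,\dots,\mathsf w_Q$ with $\sum_j\mathsf w_j=1$ and $\sum_j\mathsf w_j2^{-ij}=0$ for $1\le i\le Q$. Put
$$S_l=\sum_{j=0}^Q\mathsf w_j\,S(2^jk_n,l),\qquad 0\le l\le2J.$$

**Extrapolation.** Let $\mathsf E$ be the shift, $(\mathsf ES)_l=S_{l+1}$. For $\lambda\in[4^H,2]^J$ put
$$\Pi_\lambda=\prod_{i=1}^J\frac{\mathsf E-\lambda_i}{1-\lambda_i}.$$
Let $\hat\lambda$ be the lexicographically smallest minimizer of $\max_{0\le l\le J}|(\Pi_\lambda S)_l-(\Pi_\lambda S)_0|$. The estimator is
$$\hat V_n=(\Pi_{\hat\lambda}S)_0 .$$
This is a constrained form of Prony–Shanks extrapolation [17].

Finally, let $\hat\Sigma_n=2h\sum_{t\in\mathcal T}\operatorname{tr}[(\hat c_t\nabla g(\hat c_t))^2]$, computed with $(k,l)=(k_n,0)$.

### Results

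**Theorem 1.** *In restriction to $\Omega_0$,*
$$\sqrt n\,(\hat V_n-V)\longrightarrow\sqrt\Sigma\;\mathcal N\quad\text{stably in law},\qquad \hat\Sigma_n\xrightarrow{\ \mathbb P\ }\Sigma,$$
*where $\mathcal N$ is standard normal and independent of the original space. In particular, $\sqrt{n/\hat\Sigma_n}\,(\hat V_n-V)$ is asymptotically standard normal on $\Omega_0\cap\{\Sigma>0\}$.*

*Under (B), $\mathbb E|\hat V_n-V|\le Cn^{-1/2}$ for $n\ge n_0$. Here $C$ and $n_0$ depend only on the bounds in (B), the $H_a$ and the tuning constants.*

As in the semimartingale theory, we establish efficiency in submodels without leverage. Suppose that $X_0=0$, $\mu=0$, $\mathcal J=0$, $D=\mathbb R^q$, and that $O$ is the positive definite cone. Suppose also that the coordinates of $W$ entering $X$ are independent of $Y$. Replace $\sigma$ by $\sigma_\theta=\exp(\theta c\nabla g(c))\,\sigma$, and let $V_\theta$ be the corresponding functional.

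**Proposition 2.** *For any estimators $T_n$, even if they may use the whole path of $Y$,*
$$\lim_{R\to\infty}\liminf_{n\to\infty}\sup_{|\theta|\le R/\sqrt n}n\,\mathbb E_\theta(T_n-V_\theta)^2\ge\mathbb E\Sigma .$$

Now drop the Volterra structure. Fix $\gamma\in(0,1/2)$, $m\ge2$ and $L>0$. Let $\mathcal C$ be the class of one-dimensional models $X_t=\int_0^t\sqrt{c_s}\,dW_s$ in which $c$ is continuous and adapted, $1/2\le c\le2$, and $\|c_t-c_s\|_{L^m}\le L|t-s|^\gamma$.

**Theorem 3.** *Let $g\in C^2([1/2,2])$ with $g''(1)\ne0$, and let $r_n=n^{-2\gamma/(2\gamma+1)}$. Some estimators satisfy $\sup_{\mathcal C}\mathbb E|T_n-V|\le Cr_n$. Conversely, for some $a>0$,*
$$\liminf_{n\to\infty}\ \inf_{T_n}\ \sup_{\mathcal C}\ \mathbb P(|T_n-V|\ge a\,r_n)\ge\tfrac13 .$$

**Scope.** Theorem 1 asks for more smoothness of $g$ than [10, 11], and it does not cover microstructure noise. Its constants grow quickly as $H\downarrow0$, and no claim is made about finite samples.

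## 3. Reductions

From now on $k=2^jk_n$ with $j\le Q$, and $l\le2J$. Thus $\delta\asymp1/n$. The condition on $\kappa$ gives
$$h^{1/2+H}=o(\delta^{1/2}),\qquad\text{equivalently}\qquad h^H=o(k^{-1/2}). \tag{2}$$

**Localization.** A semimartingale is the sum of a local martingale with bounded jumps and a process of finite variation. So $Z=Z_0+N+A$, with $N$ a locally bounded local martingale and $A$ of finite $p$-variation.

Let $\tau$ be the first time that $Y$ leaves a compact set $D_0\subset D$, or that a localizing time for $\mu$, $\zeta$, $N$ or the $p$-variation of $A$ is reached. The events $\{\tau>1\}$ exhaust $\Omega_0$. Stop $N$ at $\tau$, stop $A$ just before $\tau$, and set $\mu$ and $\zeta$ to zero after $\tau$. Replace $\sigma$ and $\eta$ by smooth compactly supported functions that agree with them on $D_0$.

The modified equation (1) has Lipschitz coefficients, so Picard iteration gives a solution $\tilde Y$. The fractional Gronwall inequality, applied to the bounded function $t\mapsto\mathbb E[|Y_t-\tilde Y_t|^21_{\{t<\tau\}}]$, shows that $\tilde Y=Y$ before $\tau$. We may therefore assume (B), except for the condition on $g$, which is treated below.

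**The continuous part.** Let $X^c=X-\mathcal J$. Let $[s]$ be the last multiple of $\delta$ before $s$, and put $U_s=X^c_s-X^c_{[s]}$. A bar denotes the average over $[t,t+h]$. By Itô's formula, the untruncated version of $\hat c_t$ built from $X^c$ is
$$\hat c^{\,\circ}_t=\bar c_t+M_t+D_t, \tag{3}$$
where, writing $\operatorname{sym}x=x+x^\top$,
$$M_t=\frac1h\operatorname{sym}\int_t^{t+h}U_s(\sigma(Y_s)dW_s)^\top,\qquad D_t=\frac1h\operatorname{sym}\int_t^{t+h}U_s\mu_s^\top ds.$$
For every $m$, we have $\|M_t\|_m\le C_mk^{-1/2}$ and $\|D_t\|_m\le C_m\delta^{1/2}$.

**Price jumps.** Let $x$ and $y$ be the increments of $X^c$ and $\mathcal J$ over one step. Then
$$\big|(x+y)(x+y)^\top1_{\{|x+y|\le u_n\}}-xx^\top\big|\le Cu_n(|y|\wedge u_n)+C|x|^21_{\{|x|>u_n/2\}}.$$
The moments of the last term decay faster than any power of $n$. The first term on the right is at most $Cu_n^2$. Its conditional mean is at most $C\delta u_n^{2-r}$, by subadditivity of $|y|\wedge u_n$ over the jumps. Hence
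$$\mathbb E\,h\sum_t|\hat c_t-\hat c^{\,\circ}_t|=O(u_n^{2-r})=o(n^{-1/2}). \tag{4}$$
The Burkholder–Rosenthal inequality for nonnegative adapted summands also gives
$$\mathbb E|\hat c_t-\hat c^{\,\circ}_t|^m\le C_m\big(u_n^{(2-r)m}+n(u_n^2/h)^m\big).$$
Since $u_n^2/h\le n^{1-\kappa-2\varpi}$ is a negative power of $n$, taking $m$ large shows that $\max_t|\hat c_t-\bar c_t|\to0$ in probability. The same statements hold for $\check c$.

On $\{\tau>1\}$, every $\bar c_t$ lies in the convex hull of $c(D_0)$, which is a compact subset of $O$. We may thus cut off $g$ and assume (B) in full.

Now $g$ and $\nabla g$ are bounded and Lipschitz, and $\mathbb E[|\check c^{\,\circ}_t-\hat c^{\,\circ}_t|\mid\mathcal F_t]\le C$. By (4), passing to $X^c$ changes $S(k,l)$ and $\hat\Sigma_n$ by $o(n^{-1/2})$ in $L^1$.

In Sections 4–6 we therefore assume that (B) holds, that $X$ is continuous, and that there is no truncation.

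## 4. An expansion for time averages of Volterra processes

This section contains the main probabilistic step. It uses Itô calculus along the forward curve, as in [18, 6], and a dyadic martingale decomposition in the spirit of stochastic sewing [13].

Let $K_a(x)=x^{H_a-1/2}$ and $K=\operatorname{diag}(K_a)$. Define the forward curve and its slope by
$$G_t(x)=Z_t+\int_0^tK(t+x-s)\eta(Y_s)\,dW_s,\qquad \dot G_t(x)=\int_0^tK'(t+x-s)\eta(Y_s)\,dW_s .$$
The Burkholder inequality and the stochastic Fubini theorem give
$$\|\dot G^a_t(x)\|_m\le C_mx^{H_a-1},\qquad G_t(x)=Y_t+\int_0^x\dot G_t(w)\,dw. \tag{5}$$
By (B), there is a bounded nondecreasing deterministic function $\Lambda$ such that
$$\mathbb E|Z_t-Z_s|^2+\mathbb E|A_t-A_s|^p\le\Lambda(t)-\Lambda(s),\qquad s\le t. \tag{6}$$

In this section $h\in(0,1]$ is arbitrary. For an arbitrary offset $\tau\in\mathbb R$, write
$$\langle\Psi\rangle=h\sum_{t\in(\tau+h\mathbb Z)\cap[0,1]}\Psi_t .$$
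By (6), if $\Psi_t$ is an increment of $Z$ over a deterministic subinterval of $[t-z,t+z]$ and $z\ge h$, then $\mathbb E\langle|\Psi|^2\rangle\le Cz$.

For $x\in[0,\infty)^\ell$, put $|x|=\max_i x_i$ and $G_t(x)=(G_t(x_1),\dots,G_t(x_\ell))$. The vector $x+z$ has coordinates $x_i+z$. A *local integral* is a linear functional on $C_b^\infty((\mathbb R^q)^\ell)$ of the form
$$I(F)=\int_0^1\phi(Y_s)\,(\partial^\nu F)(Y_s,\dots,Y_s)\,ds,$$
with $\phi\in C_b^\infty$ and $\nu$ a multi-index.

**Proposition 4.** *Let $\max(h,|x|)\le\rho\le2$ and $0<w\le\rho$. The following expansions hold as finite sums. The local integrals $I_\iota$ and the deterministic Borel functions $\mathsf p_\iota,\mathsf q_\iota$ do not depend on $F,h,\tau,\rho$. The remainders are in $L^1$, and their constants depend on $F$ only through a $C^N_b$ norm of fixed order.*

**(I)** *For $\beta\le1/2$,*
$$\langle F(G(x))\rangle=\sum_\iota\mathsf p_\iota(x)I_\iota(F)+O(\rho^\beta).$$
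*Each $\mathsf p_\iota$ is homogeneous of some degree $\alpha\in\Gamma\cup\{0\}$ with $\alpha<\beta$, and $|\mathsf p_\iota(x)|\le C|x|^\alpha$.*

**(II)** *For $\beta\le1/2$,*
$$\langle F(G(x))\,\dot G^a(w)\rangle=\sum_\iota\mathsf q_\iota(x,w)I_\iota(F)+O(w^{H_a-1}\rho^\beta).$$
*Each $\mathsf q_\iota$ is homogeneous of some degree $\alpha-1$, with $\alpha\in\Gamma$ and $H_a<\alpha<H_a+\beta$, and $|\mathsf q_\iota(x,w)|\le Cw^{H_a-1}(|x|\vee w)^{\alpha-H_a}$.*

**(III)** *For $\beta\le1/2+H$, the average $\langle F(G(x))-F(Y,\dots,Y)\rangle$ has an expansion as in (I), with all degrees in $\Gamma$.*

**Proof.** For $\beta\le0$, all three statements hold with empty sums, by (5). We proceed by induction in steps of $H$, for all $\ell$ simultaneously. Assume (I) and (II) at all levels up to $\beta-H$. We may assume $\rho\le1$, since for $\rho\in[1,2]$ every term is bounded by a constant times the claimed remainder.

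*Proof of (III).* By (5),
$$F(G_t(x))-F(Y_t,\dots,Y_t)=\sum_{i,a}\int_0^1x_i\,\partial_{ia}F(G_t(vx))\,\dot G^a_t(vx_i)\,dv,$$
where terms with $x_i=0$ are omitted. Apply (II) at level $\beta-H_a$. The remainder is at most $Cx_i^{H_a}\rho^{\beta-H_a}\le C\rho^\beta$. The coefficients are
$$\int_0^1x_i\,\mathsf q(vx,vx_i)\,dv=\frac{x_i\,\mathsf q(x,x_i)}\alpha .$$
They are homogeneous of degree $\alpha<\beta$ and bounded by $C|x|^\alpha$. This argument is valid up to $\beta=1/2+H$.

*Proof of (II).* For $y\in(\mathbb R^q)^\ell$ and $y_0\in\mathbb R^q$, set
$$F^{ib}(y,y_0)=(\eta^a\!\cdot\eta^b)(y_0)\,\partial_{ib}F(y),\qquad F^{ib,i'b'}(y,y_0)=\tfrac12(\eta^b\!\cdot\eta^{b'})(y_0)\,\partial_{ib}\partial_{i'b'}F(y).$$
A local integral of either function is a local integral of $F$. We claim that
$$\begin{aligned}F(G_t(x))\dot G_t^a(w)={}&\sum_{i,b}\int_0^tK_a'(w+z)K_b(x_i+z)\,F^{ib}(G_{t-z}(x+z,0))\,dz\\&+\sum_{i,b,i',b'}\int_0^tK_b(x_i+z)K_{b'}(x_{i'}+z)\,F^{ib,i'b'}(G_{t-z}(x+z,0))\,\dot G^a_{t-z}(w+z)\,dz+\mathcal E_t,\end{aligned} \tag{7}$$
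where $\|\langle\mathcal E\rangle\|_1\le Cw^{H_a-1}\rho^{1/2}$.

To prove this, fix $t$. The processes $v\mapsto G_v(x_i+t-v)-Z_v$ and $v\mapsto\dot G^a_v(w+t-v)$ are continuous martingales on $[0,t]$, starting at zero.

Put $z_0=0$ and $z_j=2^j\rho$ for $j\ge1$. On each piece $[(t-z_{j+1})^+,t-z_j]$ with $z_j<t$, freeze $Z$ at the left endpoint. Apply Itô's formula on that piece to $F(G_v(x+t-v))\dot G^a_v(w+t-v)$. Then restore the true $Z$ and sum over the pieces. This gives (7), where $\mathcal E$ consists of the stochastic integrals and the errors made in restoring $Z$.

Let $d_j=(w+z_j)^{H_a-1}$. On piece $j$ we have
$$\|\dot G^a_v(w+t-v)\|_2\le Cd_j,\qquad \|K_a'(w+\cdot)\|_{L^2(z_j,\infty)}\le Cd_j,\qquad \|K_b(x_i+\cdot)\|_{L^2(0,1)}\le C.$$
So the stochastic integral over piece $j$ has $L^2$ norm at most $Cd_j$. The integrals belonging to $t$ and $t'$ are orthogonal when $|t-t'|>z_{j+1}$. Their grid average therefore has $L^2$ norm at most $Cz_{j+1}^{1/2}d_j$.

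The errors from restoring $Z$ occur at the right endpoint and inside the $dz$ integrals. Each contains an increment of $Z$ within $[t-z_{j+1},t]$. By (6), Cauchy–Schwarz and the same three bounds, their grid average has $L^1$ norm at most $Cz_{j+1}^{1/2}d_j$. Since $H_a<1/2$,
$$\sum_jz_{j+1}^{1/2}d_j\le C\rho^{1/2}w^{H_a-1}+C\sum_{j\ge1}(2^j\rho)^{H_a-1/2}\le C\rho^{1/2}w^{H_a-1}.$$
This proves the claim.

We next need two kernel estimates. For $0<\vartheta\le1/2$ and $0<w\le\rho$,
$$\begin{aligned}\int_0^\infty|K_a'(w+z)|\,z^{H_b-1/2}(\rho+z)^{\vartheta-H_b}\,dz&\le Cw^{H_a-1}\rho^\vartheta,\\ \int_0^\infty z^{H_b+H_{b'}-1}(w+z)^{H_a-1}(\rho+z)^{\vartheta-H_b-H_{b'}}\,dz&\le Cw^{H_a-1}\rho^\vartheta.\end{aligned} \tag{8}$$
On $z\le\rho$, use Cauchy–Schwarz in the first integral and $(w+z)^{H_a-1}\le w^{H_a-1}$ in the second. On $z>\rho$, both integrands are at most $Cz^{H_a+\vartheta-2}$, which is integrable because $H_a+\vartheta<1$.

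Now average (7) over the grid. For fixed $z\in[0,1]$, the points $t-z$ form a shifted grid in $[0,1-z]$. Completing this grid to $[0,1]$ costs $O(\rho+z)$ in the first average and $O((w+z)^{H_a-1}(\rho+z))$ in the second.

Apply (I) at level $\beta-H_b$ to the first average, and (II) at level $\beta-H_b-H_{b'}$ to the second, both with $\rho+z$ in place of $\rho$. The completion errors are dominated by the resulting remainders. By (8) with $\vartheta=\beta$, these remainders integrate to $O(w^{H_a-1}\rho^\beta)$.

In the main terms, extend the $z$ integrals from $[0,1]$ to $[0,\infty)$. This costs $O(1)$, which is acceptable because $w^{H_a-1}\rho^\beta\ge1$. The new coefficients are
$$\int_0^\infty K_a'(w+z)K_b(x_i+z)\,\mathsf p(x+z,0)\,dz$$
and
$$\int_0^\infty K_b(x_i+z)K_{b'}(x_{i'}+z)\,\mathsf q((x+z,0),w+z)\,dz .$$
They are homogeneous of degree $\alpha'-1$, where $\alpha'=\alpha+H_a+H_b$ and $\alpha'=\alpha+H_b+H_{b'}$ respectively. In both cases $\alpha'\in\Gamma$ and $H_a<\alpha'<H_a+\beta$. The required bound on them is (8) with $\vartheta=\alpha'-H_a$ and $\rho=|x|\vee w$.

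*Proof of (I).* Let $f(y)=F(y,\dots,y)$, and let $\mathcal R(\tau)=\langle f(Y)\rangle$, viewed as an $h$-periodic function of the offset. By (III), it suffices to show that
$$\mathcal R(\tau)=\int_0^1f(Y_s)\,ds+O(h^\beta).$$

Let $0\le u\le h$ and $t\ge u$. Apply Itô's formula to $f(G_v(t-v))$ on $[t-u,t]$, with $Z$ frozen as above. This gives
$$f(Y_t)=f(G_{t-u}(u))+\frac12\sum_{b,b'}\int_0^uK_b(z)K_{b'}(z)\,(\eta^b\!\cdot\eta^{b'})(Y_{t-z})\,\partial_{bb'}f(G_{t-z}(z))\,dz+\mathcal E_t,$$
with $\|\langle\mathcal E\rangle\|_1\le Ch^{1/2}$.

Average over the grid; boundary terms cost $O(h)$. Use (III) for the first term and (I) at level $\beta-H_b-H_{b'}$ for the second, with $\rho=h$. We obtain
$$\mathcal R(\tau)-\mathcal R(\tau-u)=\mathcal P(u)+O(h^\beta),$$
where $\mathcal P(u)$ does not depend on $\tau$.

The left side has average zero over a period in $\tau$, so $\mathcal P(u)=O(h^\beta)$. Finally, average over $u\in[0,h]$ and use $h^{-1}\int_0^h\mathcal R(\tau-u)\,du=\int_0^1f(Y_s)\,ds$. ∎

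## 5. The bias of a block

Return to $h=k\delta$. From now on $\langle\Psi\rangle=h\sum_{t\in\mathcal T}\Psi_t$. For bounded $\Psi$ this differs from a full grid average by $O(h)$. Write $\mathbb E_t=\mathbb E[\,\cdot\mid\mathcal F_t]$.

Let $\mathcal W_k$ be the average of $k$ independent matrices $zz^\top$, with $z$ a standard normal vector. Put
$$f=g\circ c,\qquad f_k(y)=\mathbb E\,g\big(\sigma(y)\mathcal W_k\sigma(y)^\top\big).$$
Expand $g(\sigma\mathcal W_k\sigma^\top)$ around $\mathcal W_k=\mathrm{Id}$ to order $2Q+1$. The centered moments of a sample mean are polynomials in $1/k$ without constant term. Hence, for some $f^{(i)}\in C_b^\infty$,
$$f_k=f+\sum_{i=1}^Qk^{-i}f^{(i)}+O(k^{-Q-1})\quad\text{in every }C_b^N\text{ norm}. \tag{9}$$

We first study a block on which $Z$ is frozen and there is no drift. For $s\in[t,t+h]$, let
$$Y'_s=G_t(s-t)+\int_t^sK(s-v)\eta(Y'_v)\,dW_v,\qquad X'_s=\int_t^s\sigma(Y'_v)\,dW_v .$$
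Primes denote quantities built from $X'$ and $Y'$. Define
$$\mathcal B_t=\mathbb E_t\big[g(\hat c'_t)-\overline{f_k(Y')}_t\big].$$

**Lemma 5.** *There are random variables $\Xi_\alpha(k)$, not depending on $h$, such that, uniformly in $k$,*
$$\Big\|\langle\mathcal B\rangle-\sum_{\alpha\in\Gamma,\ \alpha<1/2+H}h^\alpha\,\Xi_\alpha(k)\Big\|_1\le Ch^{1/2+H}.$$

**Proof.** Rescale time by setting $B_v=h^{-1/2}(W_{t+hv}-W_t)$. For $0\le v\le u\le1$, put
$$\theta^a_v(u)=G^a_t(hu)+h^{H_a}\int_0^vK_a(u-s)\,\eta^a(Y'_{t+hs})\,dB_s .$$
Then $\theta_v(v)=Y'_{t+hv}$, and $\|\theta_v(u)-Y_t\|_m\le C_mh^H$ for every $m$.

Let $I_j=((j-1)/k,j/k]$ and $\xi^j_v=\int_{[0,v]\cap I_j}\sigma(\theta_s(s))\,dB_s$. Then
$$g(\hat c'_t)=\varphi(\xi_1),\qquad \varphi(\xi)=g\Big(\sum_{j=1}^k\xi^j\xi^{j\top}\Big).$$
The function $\varphi$ is even. Since $|\xi|$ is bounded on its support, its partial derivatives of any fixed order are bounded uniformly in $k$.

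For a function $\psi(\xi,y)$, let $\mathsf P_{s,v}\psi(\xi,y)$ be its expectation after adding to each $\xi^j$ an independent $N(0,|I_j\cap[s,v]|\,c(y))$ vector. This operator preserves parity in $\xi$ and commutes with $\xi$-derivatives. It also satisfies
$$\partial_y\mathsf P_{s,v}\psi=\mathsf P_{s,v}\partial_y\psi+\frac12\sum_j|I_j\cap[s,v]|\ \partial_yc(y)\cdot\mathsf P_{s,v}\partial^2_{\xi^j}\psi .$$
The lengths sum to at most one. So $\mathsf P_{s,v}$ preserves the property that all partial derivatives are bounded uniformly in $k$.

Call a *monomial at time $v$* an expression
$$\psi(\xi_v,Y_t)\prod_{i=1}^\ell\phi_i(\theta_v(u_i),Y_t),\qquad u_i\ge v,$$
in which $\psi$ and the $\phi_i$ have this property.

Apply Itô's formula to $s\mapsto\mathsf P_{s,v}\psi(\xi_s,Y_t)\prod_i\phi_i(\theta_s(u_i),Y_t)$ on $[0,v]$. The $\mathbb E_t$-expectation of the monomial equals the *explicit term*
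$$\mathsf P_{0,v}\psi(0,Y_t)\prod_i\phi_i(G_t(hu_i),Y_t)$$
plus an integral over $s\in[0,v]$ of weighted expectations of monomials at time $s$. These have three types. In the table, $\xi$-derivatives act on the $\xi^j$ for which $s\in I_j$.

| Type | Weight | Derivatives | New factor |
|---|---|---|---|
| 1 | $1/2$ | two in $\xi$ | an entry of $c(\theta_s(s))-c(Y_t)$ |
| 2 | $h^{H_a}K_a(u_i-s)$ | one in $\xi$, one on $\phi_i$ | an entry of $(\sigma\eta^{a\top})(\theta_s(s))$ |
| 3 | $\frac12h^{H_a+H_b}K_a(u_i-s)K_b(u_{i'}-s)$ | one on $\phi_i$, one on $\phi_{i'}$ | $(\eta^a\cdot\eta^b)(\theta_s(s))$ |

The number of terms does not depend on $k$. After removing the powers of $h$, the weights have uniformly bounded integrals over $[0,v]$.

Iterate this identity $N\ge2/H$ times, starting from $\varphi(\xi_1)$ and from $f_k(\theta_v(v))$. Consider a term that is not yet explicit. Suppose it has had $N_1$ steps of type 1, and $N_2$ derivatives on the factors $\phi_i$. Then $N_1+N_2\ge N$.

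This term carries a power of $h$ no larger than $h^{N_2H}$. It also has at least $(N_1-N_2)^+$ undifferentiated factors $c(\theta)-c(Y_t)$, each of order $h^H$ in every $L^m$. Its $L^1$ norm is therefore $O(h^{H\max(N_1,N_2)})=O(h)$.

Thus, up to $O(h)$, $\mathcal B_t$ is a finite sum of terms
$$h^\alpha\int\omega(u)\,F_u(G_t(hu,0))\,du . \tag{10}$$
Here $\omega$ is integrable, neither $\omega$ nor $F_u$ depends on $h$, and the $C_b^N$ norms of $F_u$ are bounded uniformly in $u$ and $k$.

An explicit term with an odd number of steps of type 2 vanishes, because it evaluates an odd function at $\xi=0$. So $\alpha\in\Gamma\cup\{0\}$.

When $\alpha=0$, we can take $F_u$ to vanish on the diagonal. Indeed, the two terms with no steps combine to $\int_0^1[f_k(Y_t)-f_k(G_t(hv))]\,dv$. Every other term with $\alpha=0$ has only steps of type 1, so it contains a factor $c(G_t(hu_i))-c(Y_t)$.

Average (10) over the grid and apply Proposition 4 with $\rho=h$. Use (I) at level $1/2$ when $\alpha>0$, and (III) at level $1/2+H$ when $\alpha=0$. All remainders are $O(h^{1/2+H})$. If $\mathsf p_\iota$ has degree $\alpha_\iota$, the corresponding main term is
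$$h^{\alpha+\alpha_\iota}\int\omega(u)\,\mathsf p_\iota(u,0)\,I_\iota(F_u)\,du,\qquad\alpha+\alpha_\iota\in\Gamma .$$
The integral is bounded and does not depend on $h$. Terms with exponent at least $1/2+H$ go into the remainder. ∎

## 6. Proof of Theorem 1

For quantities indexed by $t\in\mathcal T$, and possibly by $s\in[t,t+h]$, write $\Psi=O_m(\epsilon)$ if
$$\Big(\mathbb E\sum_{t\in\mathcal T}\int_t^{t+h}|\Psi_{t,s}|^m\,ds\Big)^{1/m}\le C\epsilon,$$
and define $o_m$ likewise. Hölder's inequality applies to these norms.

We use two elementary facts. First, if $\Psi_t$ is $\mathcal F_{t+h}$-measurable, orthogonality of martingale differences gives
$$\Psi=o_2(k^{-1/2})\quad\Longrightarrow\quad\|\langle\Psi_t-\mathbb E_t\Psi_t\rangle\|_2=o(\delta^{1/2}). \tag{11}$$

Second, let $\nu$ be progressive with $\mathbb E\int_0^1|\nu_v|^2dv<\infty$, and let $U^\circ_v=\int_{[v]}^v\phi_s\,dW_s$ with $\phi$ bounded. Then
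$$\int_0^1\mathbb E\big|\mathbb E_{[v]}[U^\circ_v\nu_v]\big|\,dv=o(\delta^{1/2}). \tag{12}$$
To see this, replace $\nu_v$ by $\nu_v-\mathbb E_{[v]}\nu_v$ and apply Cauchy–Schwarz. The map $\nu\mapsto\nu-\mathbb E_{[\cdot]}\nu$ is a contraction on $L^2(dv\,d\mathbb P)$. It tends to zero on bounded continuous adapted processes, which are dense among the progressive ones.

### Step 1. Freezing $Z$ and removing the drift

We show that
$$\mathbb E_t\big[g(\hat c_t)-\overline{f_k(Y)}_t\big]=\mathcal B_t+o_1(\delta^{1/2}). \tag{13}$$
On the block,
$$Y_s-Y'_s=Z_s-Z_t+\int_t^sK(s-v)\big(\eta(Y_v)-\eta(Y'_v)\big)\,dW_v .$$
In the norm defining $O_2$, the last term is at most $Ch^H$ times the left side. By (6), for large $n$,
$$Y_s-Y'_s=O_2(h^{1/2}),\qquad Y_s-Y_s'-(Z_s-Z_t)=O_2(h^{1/2+H}). \tag{14}$$

Put $e=\bar c_t-\bar c'_t$, so that $e=O_2(h^{1/2})$. By (3),
$$\hat c_t-\hat c'_t=e+(M_t-M'_t+D_t).$$
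By (14), $U-U'=O_2(\delta^{1/2}h^{1/2})$. Since $\sigma$ is bounded, we also have $\sigma(Y)-\sigma(Y')=O_m(h^{1/m})$ for $m\ge2$. The Itô isometry and Hölder's inequality then give $M-M'=O_2(k^{-1/2}h^{1/m})$ for every $m>2$. Taking $m$ close to 2 yields
$$M-M'+D=O_2(\delta^{1/2}k^{1/4}).$$

Let $M^0_t$ be $M'_t$ with $\sigma(Y'_s)$ replaced throughout by $\sigma(Y_t)$. For every $m$, we have $M^0=O_m(k^{-1/2})$ and $\hat c'_t=c_t+M^0_t+O_m(h^H)$. Hence
$$\nabla g(\hat c'_t)=\nabla g(c_t)+\nabla^2g(c_t)M^0_t+O_2(h^H+k^{-1}).$$
Taylor's formula at $\hat c'_t$ gives
$$g(\hat c_t)-g(\hat c'_t)=\nabla g(c_t)\cdot(e+M_t-M'_t+D_t)+\nabla^2g(c_t)[M^0_t,e]+o_1(\delta^{1/2}).$$
The remainder is $O_1(h^{1/2+H}+h^{1/2}k^{-1}+\delta^{1/2}k^{-1/4})$, which is negligible by (2). Similarly, by (9),
$$\overline{f_k(Y)}_t-\overline{f_k(Y')}_t=\nabla g(c_t)\cdot e+O_1(h^{1/2+H}+h^{1/2}k^{-1}).$$

The terms $\nabla g(c_t)\cdot e$ cancel. Also $\mathbb E_t(M_t-M_t')=0$, and $\mathbb E_tD_t=o_1(\delta^{1/2})$ by (12). It remains to bound $\mathbb E_t[M_t^0\otimes e]$.

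By (14), and because $\min(x,x^2)\le x^{3/2}$ for $x\ge0$,
$$e=\partial c(Y_t)\,(\bar Z_t-Z_t)+O_{4/3}(h^{3/4}+h^{1/2+H}).$$
The product of this remainder with $M^0$ is $o_1(\delta^{1/2})$. By (6) and Hölder's inequality, the part $A$ of $Z$ contributes $O_1(k^{-1/2}h^{1/p})=o_1(\delta^{1/2})$.

For the martingale part, the predictable covariation of $N$ and $W$ has a square-integrable density $\nu$, by the Kunita–Watanabe decomposition. The entries of $\mathbb E_t[M^0_t\otimes(N_s-N_t)]$ are linear combinations, with bounded coefficients, of entries of
$$\frac1h\,\mathbb E_t\int_t^s(W_v-W_{[v]})\otimes\nu_v\,dv .$$
These are $o_1(\delta^{1/2})$ by (12). This proves (13).

### Step 2. Expansion of $S(k,l)$

Let $\Psi_t=g(\hat c_t)-\overline{f_k(Y)}_t-\nabla g(c_t)\cdot M_t$. By (3), (9), (14) and (2),
$$\Psi=O_2(h^H+k^{-1}+\delta^{1/2})=o_2(k^{-1/2}).$$
So (11) and (13) give, in $L^1$,
$$\langle g(\hat c)\rangle=\int_0^1f_k(Y_s)\,ds+\langle\nabla g(c)\cdot M\rangle+\langle\mathcal B\rangle+o(n^{-1/2}).$$

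Write (3) for $\check c$ as $\check c_t=\bar c_t+\check M_t+\check D_t$. The block average cancels exactly in the difference:
$$\check c_t-\hat c_t=\check M_t-M_t+\check D_t-D_t .$$
The weight $\nabla g(\hat c_{t-h})$ is bounded and $\mathcal F_t$-measurable, and it equals $\nabla g(c_t)+o_4(1)$. By (11) and (12), the correction term in $S(k,l)$ is
$$\langle\nabla g(c)\cdot(\check M-M)\rangle+o(n^{-1/2}).$$
It therefore replaces $M$ by the full-frequency martingale $\check M$.

Put $\Theta_s=\sigma(Y_s)^\top\nabla g(c_s)\sigma(Y_s)$ and $\Delta_jW=W_{j/n}-W_{(j-1)/n}$. Define
$$L_n=\sum_{j=1}^n\Big(\Delta_jW^\top\Theta_{(j-1)/n}\Delta_jW-\tfrac1n\operatorname{tr}\Theta_{(j-1)/n}\Big).$$
Both $L_n$ and $\langle\nabla g(c)\cdot\check M\rangle$ are stochastic integrals with respect to $W$. Their integrands differ by $o(n^{-1/2})$ in $L^2(ds\,d\mathbb P)$. This holds because all coefficients are bounded, $Y_s-Y_t=O_2(h^H)$, and the omitted boundary intervals have length $O(h)$.

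By Lemma 5 and (2), we conclude that, in $L^1$,
$$S(k,l)=\int_0^1f_k(Y_s)\,ds+L_n+\sum_{\alpha\in\Gamma,\ \alpha<1/2+H}2^{\alpha l}\,(k/n)^\alpha\,\Xi_\alpha(k)+o(n^{-1/2}).$$
The jackknife weights remove the powers of $1/k$ in (9), and $k_n^{-Q-1}=o(n^{-1/2})$. Thus
$$S_l=V+L_n+\sum_{\alpha\in\Gamma,\ \alpha<1/2+H}a_{\alpha,n}\,(2^\alpha)^l+o(n^{-1/2}),\qquad0\le l\le2J, \tag{15}$$
where the random coefficients $a_{\alpha,n}$ do not depend on $l$. The sum has at most $J$ terms, and each $2^\alpha$ lies in $[4^H,2]$.

### Step 3. Extrapolation

**Lemma 6.** *Suppose that $|S_l-v-\sum_{i=1}^Ja_i\lambda_i^l|\le\epsilon$ for $0\le l\le2J$, with $\lambda\in[4^H,2]^J$ and arbitrary real $a_i$. Then*
$$|(\Pi_{\hat\lambda}S)_0-v|\le3C_0^2\,\epsilon,\qquad C_0=\Big(\frac3{4^H-1}\Big)^J.$$

**Proof.** Each filter preserves constants, and the absolute values of its coefficients sum to at most $C_0$. Since $\Pi_\lambda$ annihilates the sequences $\lambda_i^l$, we have $|(\Pi_\lambda S)_l-v|\le C_0\epsilon$ for $l\le J$. By minimality, $|(\Pi_{\hat\lambda}S)_l-(\Pi_{\hat\lambda}S)_0|\le2C_0\epsilon$ for $l\le J$.

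The filters commute. The number $(\Pi_{\hat\lambda}\Pi_\lambda S)_0=(\Pi_\lambda\Pi_{\hat\lambda}S)_0$ is therefore within $C_0^2\epsilon$ of $v$, and within $2C_0^2\epsilon$ of $(\Pi_{\hat\lambda}S)_0$. ∎

The lemma does not require $\hat\lambda$ to be close to $\lambda$. This is why no nondegeneracy condition on $\eta$ is needed. Applied to (15), it gives
$$\mathbb E|\hat V_n-V-L_n|=o(n^{-1/2}).$$

### Step 4. The limit

The summands of $\sqrt n\,L_n$ are martingale differences with fourth moments $O(n^{-2})$. Their conditional variances sum to $\frac2n\sum_j\operatorname{tr}\Theta^2_{(j-1)/n}$, which converges to $\Sigma$ in probability.

They are conditionally uncorrelated with $\Delta_jW$, by parity. Being stochastic integrals with respect to $W$, they are also conditionally uncorrelated with the increments of every bounded martingale orthogonal to $W$. These are the hypotheses of the stable martingale central limit theorem [12, Theorem IX.7.28]. Hence $\sqrt n\,L_n\to\sqrt\Sigma\,\mathcal N$ stably.

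The estimator $\hat\Sigma_n$ is consistent because $\hat c_t-c_s=o_2(1)$ and $x\mapsto\operatorname{tr}[(x\nabla g(x))^2]$ is bounded and Lipschitz.

Finally, $L_n$ and every remainder above are $O(n^{-1/2})$ in $L^1$, with constants depending only on the quantities named in the theorem. For (12), this follows from the contraction property alone. This proves the uniform bound. ∎

## 7. Proof of Proposition 2

Given $Y$, the increments of $X$ are independent centered Gaussian vectors with covariances $C_j(\theta)=\int_{(j-1)/n}^{j/n}c_\theta(Y_s)\,ds$. At $\theta=0$ we have $\partial_\theta c_\theta=2c\nabla g(c)c$. Let $\mathcal I_n(\theta)$ be the conditional Fisher information. Since $Y$ is càdlàg, uniformly in $|\theta|\le R/\sqrt n$,
$$\partial_\theta V_\theta\to\Sigma,\qquad\frac{\mathcal I_n(\theta)}n=\frac1{2n}\sum_j\operatorname{tr}\big[(C_j^{-1}\partial_\theta C_j)^2\big]\to\Sigma .$$

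Put on this interval the prior $\varrho$ with density proportional to $\cos^2(\pi\theta\sqrt n/(2R))$. Its Fisher information is $\pi^2n/R^2$. By the van Trees inequality [8], the conditional Bayes risk is at least
$$\frac{(\int\partial_\theta V_\theta\,d\varrho)^2}{\int\mathcal I_n\,d\varrho+\pi^2n/R^2}.$$
Multiplied by $n$, this converges to $\Sigma^2/(\Sigma+\pi^2/R^2)$. Take expectations, apply Fatou's lemma, and let $R\to\infty$. ∎

## 8. Proof of Theorem 3

Let $k=\lceil1/r_n\rceil$ and $h=k/n$. Then $k^{-1/2}\le h^\gamma\le Ck^{-1/2}$.

### Upper bound

Extend $g$ to a compactly supported $C^2$ function. Using untruncated block estimates at full frequency, set
$$T_n=h\sum_{t\in\mathcal T}\big[g(\hat c_{t-h})+g'(\hat c_{t-h})(\hat c_t-\hat c_{t-h})\big].$$
By Taylor's formula,
$$T_n-V=h\sum_tg'(\hat c_{t-h})M_t+O\Big(h+\sum_t\int_t^{t+h}(c_s-\hat c_{t-h})^2ds\Big).$$
The first term is a martingale of order $n^{-1/2}$. The second has expectation $O(h^{2\gamma}+1/k)$. Both are $O(r_n)$.

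### Lower bound

We construct two models in which the observations have exactly the same law. In the first, volatility depends on hidden signs. In the second, it follows the posterior means of those signs. Let $\varepsilon=\vartheta k^{-1/2}$, where $\vartheta>0$ is a small constant. The constants $C$ below do not depend on $\vartheta$.

In both models, the blocks of length $h$ are independent copies of each other. Also $c=1$ at block endpoints and on the final incomplete block. We describe the block $[0,h]$.

**First model.** Let $\psi(t)=\varepsilon\min(t/h,1-t/h)$ and $c_t=1+\chi\psi(t)$, where $\chi$ is a fair sign independent of $W$. This model lies in $\mathcal C$ for small $\vartheta$.

Given $\chi$, the normalized increments $\xi_j=\sqrt n\,(X_{j/n}-X_{(j-1)/n})$ are independent $N(0,1+\chi a_j)$, where $a_j$ is the average of $\psi$ on the $j$th sampling interval. Define
$$\pi_j=\mathbb E[\chi\mid\xi_1,\dots,\xi_j],\qquad\pi_0=\pi_{-1}=0,\qquad e_j=\psi(j/n)\,\pi_{j-1}.$$
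We regard these as fixed functions of the increments.

**Second model.** We use Gyöngy's theorem [9] in the following form. Let $w$ be adapted, bounded and bounded away from zero, and let $y_u=\int_0^u\sqrt{w_v}\,dB_v$. Put $\tilde c(u,x)=\mathbb E[w_u\mid y_u=x]$. Then the equation $dx_u=\sqrt{\tilde c(u,x_u)}\,dB_u$, $x_0=0$, has a weak solution with the same one-dimensional marginals as $y$. For Gaussian mixtures, this is the construction used in [1].

Suppose the first $j-1$ increments have been constructed. Parametrize the $j$th interval by $u\in[0,1]$. Let $e(u)=(1-u)e_{j-1}+ue_j$ and $\bar e=(e_{j-1}+e_j)/2$. Fix a smooth probability density $b$ supported in $[1/4,3/4]$, and put
$$w^\pm(u)=1+e(u)+b(u)(\pm a_j-\bar e),\qquad v^\pm(u)=\int_0^uw^\pm(s)\,ds.$$
Then $|w^\pm-1|\le C\varepsilon$ and $v^\pm(1)=1\pm a_j$.

Apply Gyöngy's theorem to the process that equals $w^\pm$ with probability $(1\pm\pi_{j-1})/2$, independently of $B$. Bayes' formula gives
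$$\tilde c(u,x)=1+e(u)+b(u)\big(a_j\pi(u,x)-\bar e\big),\qquad\pi(u,x)=\tanh\big(\operatorname{artanh}\pi_{j-1}+\mathcal L(u,x)\big),$$
where
$$\mathcal L(u,x)=\frac14\log\frac{v^-(u)}{v^+(u)}+\frac{x^2}4\Big(\frac1{v^-(u)}-\frac1{v^+(u)}\Big).$$
The function $\mathcal L$ vanishes for $u\le1/4$. Therefore
$$|\mathcal L|+|\partial_u\mathcal L|+|\partial_x\mathcal L|\le C\varepsilon(1+x^2). \tag{16}$$

The diffusion coefficient is bounded and locally Lipschitz, so the equation has a unique strong solution $x$. On the $j$th interval, let the increment of $X$ be $n^{-1/2}x_u$. Its spot variance is $\tilde c(u,x_u)$.

Conditionally on the past, $x_1$ has the law
$$\tfrac{1+\pi_{j-1}}2\,N(0,1+a_j)+\tfrac{1-\pi_{j-1}}2\,N(0,1-a_j).$$
This is the conditional law of $\xi_j$ given the earlier increments in the first model. So the observations have the same law in the two models.

**The second model lies in $\mathcal C$.** Its variance process $\tilde c$ is continuous and adapted. It equals $1+e_j$ at time $j/n$, and $|\tilde c-1|\le C\varepsilon$. By (16),
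$$\|\pi(u,x_u)-\pi(u',x_{u'})\|_m\le C\varepsilon|u-u'|^{1/2}.$$
The values of $\pi(u,x_u)$ at $u=0$ and $u=1$ are $\pi_{j-1}$ and $\pi_j$. The sequence $(\pi_j)$ is a martingale, since it has the same law as in the first model. Burkholder's inequality gives $\|\pi_j-\pi_i\|_m\le C\varepsilon|j-i|^{1/2}$. As $\varepsilon\le k^{-1/2}$, it follows that
$$\|e_j-e_i\|_m\le C\varepsilon\big(|j-i|/k\big)^{1/2},\qquad\|e_j\|_m\le C\vartheta\varepsilon .$$

The remaining term $b(u)(a_j\pi(u,x_u)-\bar e)$ vanishes at $u=0$ and $u=1$. By the same bounds and $|a_j-\psi(j/n)|\le\varepsilon/k$, its increments have $L^m$ norm at most $C\varepsilon k^{-1/2}|u-u'|^{1/2}$. Hence, on all of $[0,1]$,
$$\|\tilde c_t-\tilde c_s\|_m\le C\varepsilon\min\big(1,(|t-s|/h)^{1/2}\big)\le C\vartheta|t-s|^\gamma,$$
and
$$\|\tilde c_t-1\|_2\le C\varepsilon(\vartheta+k^{-1/2}). \tag{17}$$
So the second model lies in $\mathcal C$ for small $\vartheta$.

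**The functionals are separated.** In both models $\mathbb Ec_t=1$. In the second, this holds because $\mathbb E\pi_j=0$ and $\pi(u,x_u)$ has conditional mean $\pi_{j-1}$.

By independence of the blocks, $\int_0^1(c_t-1)\,dt=O_{\mathbb P}(\varepsilon\sqrt h)$. This is $o_{\mathbb P}(\varepsilon^2)$ because $\gamma<1/2$. So in both models
$$V=g(1)+\tfrac12g''(1)\int_0^1(c_t-1)^2dt+o_{\mathbb P}(\varepsilon^2).$$
In the first model the integral equals $(1+o(1))\varepsilon^2/12$. In the second, by (17), it is at most $\varepsilon^2/48$ with probability at least $2/3$, provided $\vartheta$ is small and $n$ is large.

There are therefore two half-lines, at distance $\Delta_*=|g''(1)|\varepsilon^2/48$ from each other, with the following property. One contains $V$ with probability $1-o(1)$ in the first model. The other contains $V$ with probability at least $2/3-o(1)$ in the second.

An estimator has the same law in both models, and it cannot be at distance less than $\Delta_*/2$ from both half-lines. Its two probabilities of erring by at least $\Delta_*/2$ thus sum to at least $2/3-o(1)$. Since $\Delta_*\asymp r_n$, the theorem follows. ∎

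## References

1. D. Brigo and F. Mercurio. Lognormal-mixture dynamics and calibration to market volatility smiles. *Int. J. Theor. Appl. Finance* 5 (2002).
2. Z. Chen, M. Cheng, C. D. Wang and Z. Xiong. High-frequency estimation of the leverage effect under rough volatility with microstructure noise. arXiv:2611.00965.
3. C. Chong, M. Hoffmann, Y. Liu, M. Rosenbaum and G. Szymanski. Statistical inference for rough volatility: Central limit theorems, *Ann. Appl. Probab.* 34 (2024); and Minimax theory, *Ann. Statist.* 52 (2024).
4. E. Clément, S. Delattre and A. Gloter. An infinite dimensional convolution theorem with applications to the efficient estimation of the integrated volatility. *Stochastic Process. Appl.* 123 (2013).
5. J. E. Figueroa-López, J. Pang and B. Wu. Estimation of integrated volatility functionals with kernel spot volatility estimators. arXiv:2407.09759.
6. P. Friz, W. Salkeld and T. Wagenhofer. Weak error estimates for rough volatility models. *Ann. Appl. Probab.* 35 (2025).
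7. J. Gatheral, T. Jaisson and M. Rosenbaum. Volatility is rough. *Quant. Finance* 18 (2018).
8. R. Gill and B. Levit. Applications of the van Trees inequality: a Bayesian Cramér–Rao bound. *Bernoulli* 1 (1995).
9. I. Gyöngy. Mimicking the one-dimensional marginal distributions of processes having an Itô differential. *Probab. Theory Related Fields* 71 (1986).
10. J. Jacod and M. Rosenbaum. Quarticity and other functionals of volatility: efficient estimation. *Ann. Statist.* 41 (2013).
11. J. Jacod and M. Rosenbaum. Estimation of volatility functionals: the case of a $\sqrt n$ window. arXiv:1212.1997.
12. J. Jacod and A. N. Shiryaev. *Limit Theorems for Stochastic Processes*, 2nd ed. Springer, 2003.
13. K. Lê. A stochastic sewing lemma and applications. *Electron. J. Probab.* 25 (2020).
14. J. Li and Y. Liu. Efficient estimation of integrated volatility functionals under general volatility dynamics. *Econometric Theory* 37 (2021).
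15. J. Li, Y. Liu and D. Xiu. Efficient estimation of integrated volatility functionals via multiscale jackknife. *Ann. Statist.* 47 (2019).
16. E. Renault, C. Sarisoy and B. Werker. Efficient estimation of integrated volatility and related processes. *Econometric Theory* 33 (2017).
17. D. Shanks. Non-linear transformations of divergent and slowly convergent sequences. *J. Math. and Phys.* 34 (1955).
18. F. Viens and J. Zhang. A martingale approach for fractional Brownian motions and related path dependent PDEs. *Ann. Appl. Probab.* 29 (2019).
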